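\documentclass[11pt, reqno]{amsart}
\usepackage{amsmath, amsthm, amssymb, enumerate}
\usepackage[authoryear, round]{natbib}
\usepackage[breaklinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lmm}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\newcommand{\ee}{\mathbb{E}}
\newcommand{\pp}{\mathbb{P}}
\newcommand{\rr}{\mathbb{R}}
\newcommand{\me}{\mathcal{E}}
\newcommand{\ve}{\varepsilon}
\newcommand{\hm}{\hat{\mu}}
\newcommand{\hs}{\hat{s}}
\newcommand{\bh}{\hat{\beta}}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}
\title[Optimal estimation without tuning parameters]{Optimal estimation without tuning parameters under an arbitrary norm}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A Gaussian mean is to be estimated over the balls of an arbitrary norm, with the radius and the noise level both unknown. We determine, up to universal constants, all risk bounds above the parametric rate that one estimator can satisfy simultaneously. The price of not knowing the noise level is governed by a ratio of Gaussian small ball probabilities. A nonrandomized convex program without tuning parameters is shown to be minimax rate-optimal for every norm, on every ball whose minimax risk lies between the parametric rate and a small fraction of the naive risk. Applications are given to regression with an arbitrary design and to matrix estimation.
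\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{General theory}\label{general}
Let $Y\sim N_n(\mu,\sigma^2I_n)$, where $n\ge3$ and neither $\mu\in\rr^n$ nor $\sigma>0$ is known. Let $K$ be a norm on $\rr^n$. We want an estimator of $\mu$ that uses only $Y$ and $K$, and whose risk $\ee\|\hm-\mu\|^2$ is as small as the size of $K(\mu)$ permits. Throughout, $\|\cdot\|$ is the Euclidean norm, $D$ is its closed unit ball, $Z\sim N_n(0,I_n)$, and $C,c$ are positive universal constants that may change from line to line.

This problem was posed by \cite{chatterjee15}. He estimates $\sigma$ by a ratio such as $K(Y)/K(Z)$, and then minimizes $K$ over a Euclidean ball around $Y$. Let $K^\circ$ be the dual norm and $w:=\ee K^\circ(Z)$. When the same norm is used in both steps, his risk bound is, up to constants,
\begin{equation}\label{old}
\sigma K(\mu)w+\frac{K(\mu)^2w^2}{n}+\sqrt n\,\sigma^2+\text{further nonnegative terms}.
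\end{equation}
He showed rate-optimality in certain ranges for the $\ell^1$ and nuclear norms, and left open the question of optimality for a general norm.

When $\sigma$ is known, the answer is understood. The minimax risk over a bounded convex set is determined by local metric entropy \citep{neykov22}, following ideas of \cite{birge83} and \cite{yb99}. Least squares may miss this rate \citep{pn24}, and estimators built from tests can adapt to the radius \citep{birge06}. Polynomial time estimators that lose logarithmic factors are available for certain type-2 bodies \citep{neykov25} and for permutation and sign invariant norms \citep{neykov26}. For unknown $\sigma$, the closest results concern unions of linear subspaces. \cite{bgh09} treat model selection, and \cite{verzelen12} shows that in sparse regression, joint adaptation to sparsity and variance breaks down in ultra-high dimension; see also \cite{ghv12}.

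In this section we solve the problem with unknown $\sigma$ for every norm. The main results are Theorem \ref{mainthm}, which gives an estimator and a lower bound of the same form, and Theorem \ref{kraft}, which describes all attainable risk bounds. We keep the two-step plan of \cite{chatterjee15}, but change both steps.

To cover rank deficient designs, we allow $K$ to be the gauge of any compact, convex, origin-symmetric set $B\ne\{0\}$. Thus $K$ is a norm on the span $V$ of $B$, and is infinite off $V$. We always assume that $\mu\in V$. Put $B_t:=tB$ and $B_\infty:=V$. Let
\[
R(t):=\inf_\delta\sup_{\mu\in B_t}\ee\|\delta(\mu+Z)-\mu\|^2\le n.
\]
A statistician who knows $\sigma$ and knows that $K(\mu)\le t\sigma$ has minimax risk $\sigma^2R(t)$. We compare this with the \emph{profile} of a possibly randomized estimator $\delta$,
\[
\me_\delta(t):=\sup\bigl\{\sigma^{-2}\,\ee\|\delta(Y)-\mu\|^2:\ \sigma>0,\ K(\mu)\le t\sigma\bigr\}.
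\]
Always $\me_\delta\ge R$, and the naive estimator $Y$ has profile $n$. An estimator with $\me_\delta(0)=R(0)=0$ vanishes almost everywhere, so some additive slack is needed. We allow the parametric rate, and take $1+R(t)$ as the benchmark.

The first step turns an estimate of the noise level into an estimate of $\mu$. Call a set \emph{separated} if its points are at mutual distances greater than $1/2$. Let $U(\rho):=\{u\in V:\|u\|=1,\ \rho K(u)<1\}$, and for $1\le k\le n$ let
\[
\rho_k:=\inf\{\rho>0:\text{every separated subset of $U(\rho)$ has at most $5^k$ points}\}.
\]
Fix a maximal separated subset $N_k$ of $U(\rho_k)$, and let $H_k(v):=\max_{u\in N_k}|u\cdot v|$, an empty maximum being zero. Also put $\rho_0:=\max_{x\in B}\|x\|$ and $H_0:=0$. Then $\rho_0\ge\rho_1\ge\cdots\ge\rho_n$, and $\rho_k=0$ for $k\ge\dim V$ by a comparison of volumes. For $y\in\rr^n$ and $s\ge0$, consider the following convex program in $(\nu,L)$:
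\begin{equation}\label{program}
\begin{split}
&\text{minimize } L\text{ subject to } K(\nu)\le L\text{ and}\\
&\qquad H_k(y-\nu)\le4s\sqrt k+\rho_kL\quad\text{for }1\le k\le n.
\end{split}
\end{equation}
It is feasible, since $\nu$ can be the projection of $y$ on $V$. Let $\Psi(y,s)$ be the optimal $\nu$ of least Euclidean norm.

\begin{thm}\label{meanthm}
Let $\hs\ge0$ be any random variable defined jointly with $Y$, and let $t=K(\mu)/\sigma$. Then
\[
\ee\|\Psi(Y,\hs)-\mu\|^2\le C(1+R(t))(\sigma^2+\ee\hs^2)+Cn\sigma^2\,\pp(\hs<\sigma).
\]
\end{thm}
The idea is that $\|v\|\le\rho_kK(v)+2H_k(v)$ for all $v\in V$, while Fano's inequality shows that $k+t^2\rho_k^2\le C(1+R(t))$ for some $k$. Constraining finitely many linear functionals of the residual is an old device, found in \cite{nemirovski85}, in the Dantzig selector of \cite{ct07}, and in the polyhedral estimates of \cite{jn20}. What matters here is that $\hs$ need not be consistent. It should rarely fall below $\sigma$, and otherwise be as small as possible.

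The second step constructs such an $\hs$. Let $Z_V$ be the projection of $Z$ on $V$, let $\Gamma$ be its law, and let $q:=n-\dim V$. For $t\in(0,\infty]$ and $\lambda>0$, define
\[
\pi(t,\lambda):=\lambda^{-q}\,\frac{\Gamma(B_t/\lambda)}{\Gamma(B_t)},\qquad d(t):=n-\ee\bigl(\|Z_V\|^2\mid Z_V\in B_t\bigr).
\]
When $V=\rr^n$, $\pi(t,\lambda)$ is simply $\pp(K(Z)\le t/\lambda\mid K(Z)\le t)$. The number $d(t)$ plays the role of the residual degrees of freedom. Let $\Phi_t$ be the gauge of $B_t+\sqrt{d(t)}\,D$, and let $M:=(\ee K(Z)^2)^{1/2}$, which is infinite if $V\ne\rr^n$.

Put $\lambda_j:=2^{j+11}$. Given a sequence $0<T_0\le T_1\le\cdots\le\infty$, let $J:=\{j:T_j\le M/4\}$ and $\pi_j:=\pi(T_j,\lambda_j)$, and define
\begin{align}
\hs&:=\min\Bigl\{\inf_{j\in J}4\lambda_j\Phi_{T_j}(Y),\ \inf_{j\notin J}\frac{\lambda_jK(Y)}{T_j}\Bigr\},\label{sdef}\\
Q&:=\sum_{j\in J}\pi_j+\sup_{j\notin J}\pi_j.\label{qdef}
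\end{align}
Here an empty infimum is $\infty$ and an empty supremum is $0$.

\begin{thm}\label{scalethm}
For every $\mu$ and $\sigma$, we have $\pp(\hs<\sigma)\le Q$. If $K(\mu)\le T_j\sigma$, then $\ee\hs^2\le C4^j\sigma^2$.
\end{thm}
The proof rests on two facts. A Gaussian vector typically lies within distance about $\sqrt{d(t)}$ of $B_t$. Also, enlarging $B_t$ by that distance costs a factor exponential in $d(t)$ in small ball probability, which is recovered by shrinking the set by a constant factor.

Theorems \ref{meanthm} and \ref{scalethm} show that the estimator $\Psi(Y,\hs)$ has profile
\begin{equation}\label{combined}
\me(t)\le C4^j(1+R(t))+CnQ\qquad\text{whenever } t\le T_j.
\end{equation}
There is a natural choice of the sequence. For $\alpha\in[n^{-2},1/2]$ and $0<t<\infty$, define $\tau_\alpha(t)>1$ by
\[
\pi(t,\tau_\alpha(t))=\alpha,
\]
and let $\tau_\alpha(0):=1$. When $V=\rr^n$, this says that $t/\tau_\alpha(t)$ is the $\alpha$-quantile of $K(Z)$ given $K(Z)\le t$. Let $\hm_\alpha:=\Psi(Y,\hs)$, where $\hs$ is built from $T_j:=\sup\{t:\tau_\alpha(t)\le\lambda_j\}$. The proposed estimator is
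\[
\hm:=\hm_{\alpha_n},\qquad\alpha_n:=\frac1{n\log n}.
\]
It is nonrandomized and depends only on $Y$ and $K$.

\begin{thm}\label{mainthm}
For every $K$, every $\alpha\in[n^{-2},1/2]$ and every $t\ge0$, the following hold.
\begin{enumerate}[(a)]
\item $\me_{\hm_\alpha}(t)\le C(1+R(t))\tau_\alpha(t)^2+Cn\alpha\log(1/\alpha)$. In particular,
\[
\me_{\hm}(t)\le C(1+R(t))\,\tau_{\alpha_n}(t)^2.
\]
\item Every estimator $\delta$ with $\me_\delta(0)\le10^{-5}n\alpha$ satisfies
\[
1+\me_\delta(t)\ge c\,(1+R(t))\,\tau_\alpha(t)^2.
\]
\end{enumerate}
\end{thm}
Thus the price of not knowing $\sigma$ is the factor $\tau_\alpha(t)^2$, where $\alpha$ records how much better than $Y$ the estimator is at the origin. For the lower bound, we draw $\mu$ from a Gaussian law conditioned on a $K$-ball and add noise of size $1/\lambda$. The resulting data have density at most $1/\pi(t,\lambda)$ with respect to pure noise of size $1$. An estimator must nearly reproduce such data, and so it must also reproduce pure noise with probability of order $\pi(t,\lambda)$.

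The next result makes the bounds explicit. Let $k_*:=\lfloor n/1600\rfloor$ and $\rho_*:=\rho_{k_*}$.

\begin{cor}\label{explicit}
For every $K$ and $t\ge0$, the following hold.
\begin{enumerate}[(a)]
\item If $1+R(t)\le cn$, then $\me_{\hm}(t)\le C(1+R(t))$.
\item In all cases,
\[
\me_{\hm}(t)\le C(1+R(t)+t^2\rho_*^2)\le C\min_{0\le k\le k_*}(1+k+t^2\rho_k^2).
\]
Consequently,
\[
\ee\|\hm-\mu\|^2\le C\Bigl(\sigma K(\mu)w+\frac{K(\mu)^2w^2}{n}+\sigma^2\Bigr).
\]
\item Let $V=\rr^n$. Every estimator with $\me_\delta(0)\le10^{-6}n$ satisfies
\[
1+\me_\delta(t)\ge c\,(1+R(t))(1+t^2/M^2).
\]
If $\pp(K(Z)\le\theta M)\le\alpha_n/2$ for some $\theta\in(0,1]$, then
\[
\me_{\hm}(t)\le C\theta^{-2}(1+R(t))(1+t^2/M^2).
\]
\end{enumerate}
\end{cor}
Part (a) is adaptive rate-optimality, with no condition on the norm. Part (b) improves \eqref{old}. Part (c) shows that the restriction in (a) cannot be dropped. It also shows that if $K(Z)$ is mildly concentrated, then $\hm$ is rate-optimal at all radii among all estimators that substantially improve on $Y$ at the origin.

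For a general norm, the two parts of Theorem \ref{mainthm} differ by the term $n\alpha\log(1/\alpha)$, where one would hope for $n\alpha$. The following theorem closes this gap by identifying every attainable profile.

\begin{thm}\label{kraft}
Let $\varphi:[0,\infty)\to[1,\infty)$ be nondecreasing, with $\varphi(t)\le n$ for some $t>0$. Let $T_j:=\sup\{t:\varphi(t)\le4^jn\}$, and define $Q$ by \eqref{qdef}.
\begin{enumerate}[(a)]
\item The estimator $\Psi(Y,\hs)$ built from this sequence has profile at most $C(\varphi+R+nQ)$.
\item If some estimator has profile at most $\varphi$, then $R+nQ\le C\varphi$.
\end{enumerate}
\end{thm}
In other words, a profile $\varphi$ is attainable, up to constants, exactly when it dominates $R$ and satisfies the summability condition $Q\le C\varphi(0)/n$. A sum appears because the alternatives attached to different $j$ live on nearly disjoint sets. As a result, some norms admit no best estimator, and the logarithm in Theorem \ref{mainthm} is necessary.

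\begin{prop}\label{nobest}
Let $K(y):=\max\{n^2|y_1|,|y_2|,n^{-2}|y_3|,\ldots,n^{-2}|y_n|\}$. Fix $A\ge1$, and let $n$ be large enough depending on $A$. For each $t\in[1,n]$ there is an estimator with $\me(0)\le C$ and $\me(t)\le Cn^2t$. However, an estimator with $\me(t)\le An^2t$ for all $t\in[1,n]$ must have $\me(0)\ge cA^{-1}\log n$.
\end{prop}

The statistic $\hs$ is deliberately conservative. An accurate estimate of $\sigma$, and a version of $\hm$ for non-Gaussian errors, can be obtained from the seminorms
\[
K_k(y):=\min_{\nu\in V}\bigl(\|y-\nu\|+\rho_kK(\nu)\bigr).
\]
These are optimal values of the square-root criterion of \cite{bcw11}.

\begin{thm}\label{extthm}
Let $t=K(\mu)/\sigma$.
\begin{enumerate}[(a)]
\item The estimator $\tilde\sigma:=K_{k_*}(Y)/\ee K_{k_*}(Z)$ satisfies
\[
\ee(\tilde\sigma/\sigma-1)^2\le C(1+t^2\rho_*^2)/n.
\]
\item Suppose instead that $Y=\mu+\ve$, where the $\ve_i$ are independent and centered, with average variance $\sigma^2$. Suppose that $\ee e^{x\ve_i}\le e^{a^2\sigma^2x^2/2}$ for all $i$ and $x$, where $a\ge1$ is known. Let $k:=\lfloor n/(1600a^2)\rfloor$ and $\hs:=12aK_k(Y)/\sqrt n$. Then
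\[
\ee\|\Psi(Y,\hs)-\mu\|^2\le C(a)\,\sigma^2(1+R(t)+t^2\rho_k^2),
\]
where $C(a)$ depends only on $a$.
\end{enumerate}
\end{thm}

Unlike the program of \cite{chatterjee15}, the program \eqref{program} may have exponentially many constraints. Our last general result says that no efficient method can be optimal for all norms, if the norm is given by an oracle.

\begin{thm}\label{compthm}
Let $n$ be large. Consider any randomized algorithm that sees $Y\sim N_n(\mu,I_n)$ and has access to the norm only through at most $e^{\sqrt n}$ evaluations of $K$ or $K^\circ$. Then there is a norm $K$ with $R(1)\le2$, and a $\mu$ with $K(\mu)\le1$, for which the risk of the algorithm is at least $\sqrt n/10$.
\end{thm}
\cite{neykov25} gives evidence for such a barrier under a low-degree conjecture. The statement above is unconditional. Its proof hides a long direction in a Euclidean ball, as in oracle lower bounds for computing diameters \citep{briedenetal01}.

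\section{Application to regression}\label{regsec}
Let $Y=X\beta_0+\ve$, where $X\ne0$ is a known $n\times p$ matrix with columns $X_j$, and $\ve\sim N_n(0,\sigma^2I_n)$. Let $|\cdot|_1$ be the $\ell^1$ norm, and put $\gamma:=\max_j\|X_j\|/\sqrt n$. The main regression theorem of \cite{chatterjee15} gives a randomized estimator whose prediction risk, divided by $n\sigma^2$, is at most
\begin{equation}\label{oldreg}
C\Bigl(r+r^2+\sqrt{\tfrac{\log(p+n)}{n}}+\tfrac{\log(p+n)}{n}\Bigr),\qquad r:=\frac{|\beta_0|_1\gamma}{\sigma}\sqrt{\frac{\log(p+n)}{n}}.
\end{equation}
The term $r$ is optimal under conditions on the design \citep{rwy11}, but it is far from optimal when, for example, the columns are nearly collinear.

Bounds for arbitrary designs in terms of $|\beta_0|_1$ are also known for the square-root Lasso and its relatives; see \cite{bcw14}, \cite{lyg19} and \cite{yubien19}. \cite{derumigny18} obtains optimal sparse rates with unknown $\sigma$ under conditions on the design. For known $\sigma$, \cite{rt11} find the optimal rate for the worst design, and \cite{zhang13} comes within a logarithmic factor of the minimax risk of each given design. The following procedure attains that minimax risk up to a constant factor, without knowing $\sigma$ or $|\beta_0|_1$.
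\vskip.15in
\hrule
\begin{enumerate}[\indent Step 1:]
\item Let $B:=\{X\beta:|\beta|_1\le1\}$. From $B$ alone, determine $\rho_k$, $N_k$, and the sequence $T_j$ corresponding to $\alpha_n$.
\item Compute $\hs$ from \eqref{sdef}.
\item Minimize $L$ over all $(\beta,L)$ such that $|\beta|_1\le L$ and $H_k(Y-X\beta)\le4\hs\sqrt k+\rho_kL$ for all $k$. Let $\bh$ be a solution with $\|X\bh\|$ minimal.
\end{enumerate}
\hrule
\vskip.15in
Let $R_X$ denote the function $R$ for this $B$. Then $\sigma^2R_X(L/\sigma)$ is the minimax prediction risk over $\{|\beta_0|_1\le L\}$ for the given design.

\begin{thm}\label{regthm}
For every design, if $1+R_X(L/\sigma)\le cn$, then
\[
\sup_{|\beta_0|_1\le L}\ee\|X\bh-X\beta_0\|^2\le C\sigma^2(1+R_X(L/\sigma)).
\]
For all $\beta_0$ and $\sigma$, with $u:=|\beta_0|_1\gamma\sqrt n/\sigma$,
\begin{align*}
\frac{\ee\|X\bh-X\beta_0\|^2}{n\sigma^2}&\le\frac Cn+\frac{Cu}{n}\sqrt{\log\Bigl(e+\frac pu\Bigr)}+\frac{Cu^2}{n^2}\log\Bigl(e+\frac pn\Bigr),\\
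\ee\Bigl(\frac{\tilde\sigma}{\sigma}-1\Bigr)^2&\le\frac Cn+\frac{Cu^2}{n^2}\log\Bigl(e+\frac pn\Bigr).
\end{align*}
For errors as in Theorem \ref{extthm}(b), and with the $\hs$ given there, both prediction bounds hold with constants depending on $a$.
\end{thm}
Since $r=(u/n)\sqrt{\log(p+n)}$, the explicit prediction bound is at most $C(r+r^2+1/n)$, which improves \eqref{oldreg}. The bound for $\tilde\sigma$ likewise improves the bound $Cr^2+C\log(p+n)/n$ of \cite{chatterjee15}. The theorem also addresses the three issues raised there, namely randomization, non-Gaussian errors and unequal variances. For the last two we need a known bound on the scale-free number $a$. Outside the range $1+R_X\le cn$, Theorems \ref{mainthm} and \ref{kraft} describe what is possible for each design.

\section{Application to matrix estimation}\label{matsec}
Let $Y=A+\sigma Z$ be an $l\times m$ matrix, where $l\le m$, $n=lm\ge3$, and $Z$ has independent standard Gaussian entries. Let $K$ be the nuclear norm, so that $\|\cdot\|$ is the Hilbert--Schmidt norm. The asymptotic minimax risk of singular value thresholding was found by \cite{dg14}, and a square-root method for unknown $\sigma$ was studied by \cite{klopp14}. In our notation, \cite{chatterjee15} obtains the profile $C(\sqrt{lm}+t\sqrt m+t^2/l)$, and proves a matching lower bound for $t$ between constant multiples of $\sqrt m$ and $l\sqrt m$. The general theory gives the rate for all $t$.

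\begin{thm}\label{matthm}
Let $\psi(t):=1+\min\{t^2,t\sqrt m\}+t^2/l$. Then $\me_{\hm}(t)\le C\psi(t)$ for all $t\ge0$. Conversely, every estimator with $\me_\delta(0)\le10^{-6}lm$ satisfies $1+\me_\delta(t)\ge c\,\psi(t)$ for all $t\ge0$.
\end{thm}
The term $t^2/l$ contributes $K(A)^2/l$ to the worst-case risk however small $\sigma$ is. The theorem shows that this is a real cost of not knowing $\sigma$.

\section{Proofs}\label{proofs}
\subsection{Proof of Theorem \ref{meanthm}}
Any finite subset of $U(\rho_k)$ lies in $U(\rho)$ for some $\rho>\rho_k$. Hence $|N_k|\le5^k$. If $v\in V$ and $\|v\|>\rho_kK(v)$, then $v/\|v\|$ lies in $U(\rho_k)$, and so it is within distance $1/2$ of some $u\in N_k$. This gives $u\cdot v\ge7\|v\|/8$. Therefore
\begin{equation}\label{interp}
\|v\|\le\rho_kK(v)+2H_k(v)\qquad(v\in V,\ 0\le k\le n).
\end{equation}
Let $\xi(z):=\max_{1\le k\le n}(H_k(z)-3\sqrt k)_+$. Suppose that a random vector $\zeta$ satisfies $\ee e^{v\cdot\zeta}\le e^{\|v\|^2/2}$ for all $v$. Then for $x\ge0$,
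\begin{equation}\label{xitail}
\pp(\xi(\zeta)>x)\le\sum_{k\ge1}2\cdot5^ke^{-(3\sqrt k+x)^2/2}\le e^{-x^2/2},
\end{equation}
and so $\ee\xi(\zeta)^2\le2$.

\begin{lmm}\label{detlmm}
Let $y=\mu+\sigma z$, $\xi=\xi(z)$ and $v=\Psi(y,s)-\mu$. Then
\begin{equation}\label{crude}
\|v\|\le8s\sqrt n+6\sigma\sqrt n+2\sigma\xi.
\end{equation}
If $s\ge\sigma$, then $\|v\|\le C(s\sqrt k+\sigma\xi+\rho_kK(\mu))$ for all $1\le k\le n$.
\end{lmm}
\begin{proof}
Since $\rho_n=0$, the last constraint in \eqref{program} gives $H_n(v)\le4s\sqrt n+\sigma H_n(z)$. Now \eqref{crude} follows from \eqref{interp}.

Suppose that $s\ge\sigma$, and let $i:=\max\{k,\lceil(\sigma\xi/s)^2\rceil\}$. Then
\[
\sigma\xi\le s\sqrt i\le2s\sqrt k+\sigma\xi.
\]
If $i\ge n$, the claim follows from \eqref{crude}, so assume that $i<n$. Let $\hat L$ be the optimal value of \eqref{program}. We claim that
\begin{equation}\label{lhat}
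\rho_i\hat L\le\rho_iK(\mu)+\sigma\xi.
\end{equation}
This is trivial if $\rho_i=0$. Otherwise, let $L:=K(\mu)+\sigma\xi/\rho_i$. For $j\ge i$ we have $\sigma H_j(z)\le3s\sqrt j+\sigma\xi\le4s\sqrt j$. For $j<i$ we have $\sigma H_j(z)\le3s\sqrt j+\rho_jL$, because $\rho_j\ge\rho_i$. So $(\mu,L)$ is feasible, which proves \eqref{lhat}.

Finally, $K(v)\le\hat L+K(\mu)$ and $H_i(v)\le8s\sqrt i+\rho_i\hat L$. By \eqref{interp} and \eqref{lhat},
\[
\|v\|\le16s\sqrt i+4\rho_iK(\mu)+3\sigma\xi.
\]
Since $\rho_i\le\rho_k$, the proof is complete.
\end{proof}

\begin{lmm}\label{fano}
For each $t\ge0$ there is $k\in\{1,\ldots,n\}$ with $t^2\rho_k^2\le k\le1+64R(t)$.
\end{lmm}
\begin{proof}
Let $k\ge1$ be the least index with $t^2\rho_k^2\le k$. Suppose that $j:=k-1\ge1$. Then $\sqrt j/t<\rho_j$, so $U(\sqrt j/t)$ contains a separated set of more than $5^j$ points. Multiplying by $\sqrt j$ gives points of $B_t$ of length $\sqrt j$, at mutual distances greater than $\sqrt j/2$. Each of the corresponding Gaussian laws is at Kullback--Leibler divergence $j/2$ from $N_n(0,I_n)$. By Fano's inequality, any rule for identifying the point has average error probability at least
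\[
1-\frac{j/2+\log2}{j\log5}\ge\frac14.
\]
Hence $R(t)\ge\frac14(\sqrt j/4)^2=j/64$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{meanthm}]
Take $k$ from Lemma \ref{fano}. By Lemma \ref{detlmm}, the squared error is at most $C(k\hs^2+k\sigma^2+\sigma^2\xi^2)$ when $\hs\ge\sigma$, and at most $C\sigma^2(n+\xi^2)$ when $\hs<\sigma$. Take expectations and use \eqref{xitail}.
\end{proof}
Note that this proof works for any noise $\sigma\zeta$ with $\zeta$ as in \eqref{xitail}. Also, Lemma \ref{detlmm} with $s=\sigma=1$ gives
\begin{equation}\label{rupper}
R(t)\le C(k+t^2\rho_k^2)\qquad(0\le k\le n),
\end{equation}
where the case $k=0$ comes from the estimator $0$.

\subsection{Proof of Theorem \ref{scalethm}}
We need three known results. Let $A\subseteq V$ be closed, convex and origin-symmetric, with $\Gamma(A)>0$. First, $\Gamma(x+A)\le\Gamma(A)$ for all $x\in V$ \citep{anderson55}; we also use this in $\rr^n$. Second, $x\mapsto\log\Gamma(e^xA)$ is concave on $\rr$ \citep{cfm04}. Third, $\ee(f(Z_V)\mid Z_V\in A)\le\ee f(Z_V)$ for every convex function $f$ \citep{harge04}.

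The use of the second result for small ball estimates goes back to \cite{lo05} and \cite{kv07}. The shift argument in part (c) below is of a kind familiar from \cite{kl93}.

\begin{lmm}\label{gausslmm}
Let $t\in(0,\infty]$ and $\lambda,\lambda'\ge1$. In (c), assume that $d(t)>0$.
\begin{enumerate}[(a)]
\item $\pi(t,\lambda)$ is nondecreasing in $t$, and $\pi(t,\lambda\lambda')\le\pi(t,\lambda)(\lambda')^{-d(t)}$. In particular, $\pi(t,\lambda)\le\lambda^{-d(t)}$.
\item $\ee\dist(Z,B_t)^2\le d(t)$.
\item $\pp(\Phi_t(x+Z)\le1/(4\lambda))\le\pi(t,\lambda)$ for all $x\in\rr^n$, and $\ee\Phi_t(x+Z)^2\le9$ for all $x\in B_t$.
\item If $t\le M/4$, then $d(t)\ge1/2$.
\end{enumerate}
\end{lmm}
\begin{proof}
(a) The function $h(x):=qx+\log\Gamma(e^xB)$ is concave and strictly increasing. Changing variables to an integral over $B$ and differentiating gives $h'(x)=d(e^x)$. Since
\begin{equation}\label{hform}
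\log\pi(t,\lambda)=h(\log t-\log\lambda)-h(\log t),
\end{equation}
the claims follow for finite $t$. Letting $t\to\infty$ gives the remaining case.

(b) The function
\[
f(z):=\|z\|^2-\dist(z,B_t)^2=\sup_{x\in B_t}(2z\cdot x-\|x\|^2)
\]
is convex on $V$, and equals $\|z\|^2$ on $B_t$. By Harg\'e's inequality,
\[
n-d(t)\le\dim V-\ee\dist(Z_V,B_t)^2.
\]
It remains to note that $\ee\dist(Z,B_t)^2=q+\ee\dist(Z_V,B_t)^2$.

(c) Write $A=B_t$ and $d=d(t)$, and let a subscript $V$ denote projection on $V$. Define
\[
G(y):=\Gamma(y_V+2A)\,e^{-\|y-y_V\|^2/2}.
\]
Suppose that $y=x'+z$ with $x'\in A$ and $\|z\|^2\le d$. Then $y_V+2A\supseteq z_V+A$. By the symmetry of $A$,
\[
\Gamma(z_V+A)=e^{-\|z_V\|^2/2}\int_A\cosh(z_V\cdot v)\,d\Gamma(v)\ge e^{-\|z_V\|^2/2}\,\Gamma(A).
\]
Since $y-y_V=z-z_V$, we get $G(y)\ge e^{-d/2}\Gamma(A)$ whenever $\Phi_t(y)\le1$. On the other hand, with $\kappa=4\lambda$,
\[
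\ee G(\kappa Z)=(1+\kappa^2)^{-q/2}\,\Gamma\bigl(2A/\sqrt{1+\kappa^2}\bigr)\le\pi(t,2\lambda)\Gamma(A).
\]
By Markov's inequality and (a),
\[
\pp(\Phi_t(\kappa Z)\le1)\le e^{d/2}2^{-d}\pi(t,\lambda)\le\pi(t,\lambda).
\]
Anderson's inequality extends this to $x+Z$. For the second claim, note that $\Phi_t(x+Z)\le2+\dist(Z,B_t)/\sqrt d$ when $x\in B_t$, and use (b).

(d) By (b), $d(t)\ge q$, so we may assume that $V=\rr^n$. Suppose that $t<\infty$ and $d(t)<1/2$. Let $b$ be the Euclidean inradius of $B_t$. Then $B_t$ lies in a slab $\{x:|u\cdot x|\le b\}$ with $\|u\|=1$. By (b),
\[
1/2>\ee(|u\cdot Z|-b)_+^2\ge1-2b.
\]
So $b>1/4$, and hence $K(Z)\le t+4t\dist(Z,B_t)$. Using (b) again gives $M\le t+4t/\sqrt2<4t$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{scalethm}]
By homogeneity, take $\sigma=1$. By Lemma \ref{gausslmm}(c) and (d), the first infimum in \eqref{sdef} is less than $1$ with probability at most $\sum_{j\in J}\pi_j$. If the second infimum is not empty, then $V=\rr^n$. In that case it is less than $1$ exactly when $K(Y)<\sup_{j\notin J}T_j/\lambda_j$. By Anderson's inequality, this has probability at most
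\[
\sup_{j\notin J}\Gamma(B_{T_j}/\lambda_j)\le\sup_{j\notin J}\pi_j.
\]
Now let $K(\mu)\le T_j$. If $j\in J$, Lemma \ref{gausslmm}(c) gives $\ee\hs^2\le144\lambda_j^2$. If $j\notin J$ and $T_j<\infty$, then $(\ee K(Y)^2)^{1/2}\le T_j+M\le5T_j$, so $\ee\hs^2\le25\lambda_j^2$. If $j\notin J$ and $T_j=\infty$, then $\hs=0$.
\end{proof}

\subsection{Proofs of Theorems \ref{mainthm} and \ref{kraft}}
For the lower bounds, we may assume that $\delta$ is nonrandomized, by Jensen's inequality. Let $S:=\{y:\|\delta(y)\|\ge\sqrt n/200\}$. Taking $\mu=0$ and $\sigma=1$, we see that
\begin{equation}\label{null}
\pp(Z\in S)\le4\cdot10^4\,\me_\delta(0)/n.
\end{equation}
Take $t\in(0,\infty]$ and $\lambda>1$, and put $b:=\sqrt{1-\lambda^{-2}}$. Let $W$ be independent of $Z$, with the law of $bZ_V$ conditioned on $B_t/\lambda$. Let $P_{t,\lambda}$ be the law of $W+Z/\lambda$.

\begin{lmm}\label{priorlmm}
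For every Borel set $F$, we have $\pp(Z\in F)\ge\pi(t,\lambda)P_{t,\lambda}(F)$. Suppose also that $\pi(t,\lambda)\ge e^{-n}$, and that $\me_\delta(t')+n\le2^{-21}\lambda^2n$ for all $t'<t$. Then $P_{t,\lambda}(S)\ge0.9$.
\end{lmm}
\begin{proof}
Let $W_0$ be an unconditioned copy of $bZ_V$, independent of $Z$. Then $W_0+Z_V/\lambda$ has law $\Gamma$. Given that this sum equals $y$, the vector $W_0$ is Gaussian on $V$ with mean $b^2y$ and covariance $b^2\lambda^{-2}I$. By Bayes' formula and Anderson's inequality, the density of $W+Z_V/\lambda$ with respect to $\Gamma$ is
\[
\frac{\pp(W_0\in B_t/\lambda\mid W_0+Z_V/\lambda=y)}{\pp(W_0\in B_t/\lambda)}\le\frac{\Gamma(B_t/b)}{\Gamma(B_t/(b\lambda))}.
\]
The component of $Z/\lambda$ orthogonal to $V$ is independent of this, and has density at most $\lambda^q$ with respect to the standard Gaussian law. The product of the two bounds is $1/\pi(t/b,\lambda)$, which is at most $1/\pi(t,\lambda)$ by Lemma \ref{gausslmm}(a). This proves the first claim.

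Let $Y'=W+Z/\lambda$. The first claim and the Chernoff bound for $\|Z\|^2$ give
\[
\pp(\|Y'\|\le\sqrt n/100)\le e^n(\sqrt e/100)^n\le0.05.
\]
Since $K(W)<t/\lambda$ almost surely, the assumption on $\delta$ gives
\[
\ee\|\delta(Y')-Y'\|^2\le2\ee\|\delta(Y')-W\|^2+2n/\lambda^2\le2^{-20}n.
\]
So $\pp(\|\delta(Y')-Y'\|>\sqrt n/200)\le0.04$. Outside these two events, $Y'\in S$.
\end{proof}

\begin{lmm}\label{sumlmm}
Let $I$ be a set of nonnegative integers. For each $j\in I$, suppose that $0<T_j\le M/4$, that $\pi_j:=\pi(T_j,\lambda_j)\ge e^{-n}$, and that $\me_\delta(t)\le4^jn$ for all $t<T_j$. Then $\sum_{j\in I}\pi_j\le C\me_\delta(0)/n$.
\end{lmm}
\begin{proof}
By splitting $I$ into twelve parts, assume that its elements are congruent modulo $12$. Let $P_j:=P_{T_j,\lambda_j}$. Since $4^jn+n\le2^{-21}\lambda_j^2n$, Lemma \ref{priorlmm} gives $P_j(S)\ge0.9$.

Let $E_j:=\{y:\Phi_{T_j}(\lambda_jy)\le10\}$. Under $P_j$, the vector $\lambda_jy$ is distributed as $\lambda_jW+Z$, with $\lambda_jW\in B_{T_j}$. So $P_j(E_j)\ge0.91$ by Lemma \ref{gausslmm}(c). If $i\in I$ and $i>j$, then conditioning on $W$ and using Lemma \ref{gausslmm}(c), (a) and (d) gives
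\[
P_j(E_i)=\pp\bigl(\Phi_{T_i}(\lambda_jW+Z)\le10\cdot2^{j-i}\bigr)\le\pi(T_i,2^{i-j}/40)\le(40\cdot2^{j-i})^{1/2}.
\]
The sum of these bounds over all such $i$ is at most $\sqrt{40}/63<0.11$. The sets
\[
F_j:=(S\cap E_j)\setminus\bigcup_{i\in I,\ i>j}E_i
\]
are therefore disjoint subsets of $S$ with $P_j(F_j)\ge0.7$. By Lemma \ref{priorlmm},
\[
\pp(Z\in S)\ge\sum_{j\in I}\pp(Z\in F_j)\ge0.7\sum_{j\in I}\pi_j.
\]
Now apply \eqref{null}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mainthm}]
(a) The condition $\tau_\alpha(t)\le\lambda_j$ is equivalent to $\pi(t,\lambda_j)\le\alpha$. As $t\to0$, we have $\pi(t,\lambda_j)\to\lambda_j^{-n}<\alpha$. So $T_j>0$, and $\pi_j\le\alpha$ by continuity. For $j\in J$, Lemma \ref{gausslmm}(a) and (d) also give $\pi_j\le2^{-j/2}$. Hence
\[
Q\le\alpha+\sum_{j\ge0}\min\{\alpha,2^{-j/2}\}\le C\alpha\log(1/\alpha).
\]
Let $j$ be the least index with $\tau_\alpha(t)\le\lambda_j$. Then $t\le T_j$ and $2^j\le\tau_\alpha(t)$, so \eqref{combined} gives the bound. For the last claim, note that $n\alpha_n\log(1/\alpha_n)\le2$.

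(b) Let $\lambda:=\tau_\alpha(t)$. If $\lambda<2^{11}$, use $\me_\delta(t)\ge R(t)$. So let $\lambda\ge2^{11}$, and note that $\pi(t,\lambda)=\alpha\ge e^{-n}$. If $\me_\delta(t)+n\le2^{-21}\lambda^2n$, then Lemma \ref{priorlmm} gives $\pp(Z\in S)\ge0.9\alpha$. This contradicts \eqref{null}, which gives $\pp(Z\in S)\le0.4\alpha$. Hence
\[
\me_\delta(t)\ge(2^{-21}\lambda^2-1)n\ge2^{-22}\lambda^2n\ge2^{-23}\lambda^2(1+R(t)).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{kraft}]
(a) Let $j$ be the least index with $t\le T_j$. If $j=0$, then \eqref{combined} gives the claim, since $\varphi\ge1$. If $j\ge1$, then $\varphi(t)>4^{j-1}n$. So $4^j(1+R(t))\le8\varphi(t)$, and \eqref{combined} applies again.

(b) Suppose that $\me_\delta\le\varphi$. Then $R\le\varphi$, and $\me_\delta(t)\le4^jn$ for $t<T_j$. Lemma \ref{priorlmm} and \eqref{null} show that $\pi_j\le\max\{e^{-n},C\varphi(0)/n\}$ for every $j$. By Lemma \ref{sumlmm}, the indices $j\in J$ with $\pi_j\ge e^{-n}$ contribute at most $C\varphi(0)/n$ to $Q$. The other indices in $J$ contribute at most
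\[
\sum_{j\ge0}\min\{e^{-n},2^{-j/2}\}\le Cne^{-n}\le C/n.
\]
Since $\varphi(0)\ge1$, we get $nQ\le C\varphi(0)\le C\varphi(t)$.
\end{proof}

\subsection{Proofs of Corollary \ref{explicit}, Proposition \ref{nobest} and Theorem \ref{extthm}}
Apply \eqref{interp} to the minimizer $\nu$ in the definition of $K_k(z)$, and use $H_k(\nu)\le H_k(z)+\|z-\nu\|$. This gives
\begin{equation}\label{interp2}
\|z\|\le3K_k(z)+2H_k(z)\qquad(z\in\rr^n).
\end{equation}
We have $\ee\|Z\|\ge3\sqrt n/4$, and $\ee H_k(Z)\le5\sqrt k$ by \eqref{xitail}. Therefore
\begin{equation}\label{klower}
\ee K_{k_*}(Z)\ge\sqrt n/6.
\end{equation}

\begin{proof}[Proof of Corollary \ref{explicit}]
Write $\tau=\tau_{\alpha_n}$. By Lemma \ref{gausslmm}(a), $\tau$ is nondecreasing. By \eqref{hform}, $h(\log(t/\tau(t)))=h(\log t)+\log\alpha_n$, so $\tau(t)/t$ is nonincreasing.

We begin with (b). Since $K_{k_*}(Z)\le\dist(Z,B_t)+t\rho_*$, Lemma \ref{gausslmm}(b) and \eqref{klower} show that $d(t)\ge n/144$ whenever $t\rho_*\le\sqrt n/12$. For such $t$, Lemma \ref{gausslmm}(a) gives $\tau(t)\le\alpha_n^{-144/n}\le C$. Since $\tau(t)/t$ is nonincreasing,
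\[
\tau(t)\le C(1+t\rho_*/\sqrt n)\qquad\text{for all }t.
\]
Theorem \ref{mainthm}(a) and $R\le n$ now give the first inequality in (b). The second follows from \eqref{rupper} and the monotonicity of $\rho_k$.

If $k\ge1$ and $\rho<\rho_k$, then $B$ contains more than $5^k$ points at mutual distances greater than $\rho/2$. So Sudakov's inequality gives $\rho_k\le Cw/\sqrt k$. Clearly $\rho_0\le Cw$ as well. Optimizing over $0\le k\le k_*$ gives the last claim in (b).

For (a), take $k$ from Lemma \ref{fano}. If $64(1+R(t))\le n/1600$, then $k\le k_*$. So $t^2\rho_*^2\le k\le1+64R(t)$, and (b) applies.

For (c), Markov's inequality gives $\Gamma(B_{2M})\ge3/4$. Since $\Gamma(B_t/\tau_{1/2}(t))\le1/2$, it follows that $\tau_{1/2}(t)\ge\max\{1,t/(2M)\}$. Theorem \ref{mainthm}(b) with $\alpha=1/2$ gives the lower bound. Under the assumption on $\theta$, we have $\pi(2M,2/\theta)\le\alpha_n$, that is, $\tau(2M)\le2/\theta$. The two monotonicity properties give $\tau(t)\le(2/\theta)\max\{1,t/(2M)\}$, and Theorem \ref{mainthm}(a) completes the proof.
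\end{proof}

\begin{proof}[Proof of Proposition \ref{nobest}]
Write $\asymp$ for equality up to universal constant factors. Let $g(x):=\pp(|Z_1|\le x)\asymp\min\{x,1\}$. Then
\[
\Gamma(B_s)=g(s/n^2)\,g(s)\,g(n^2s)^{n-2}\asymp n^{-2}s\min\{s,1\}\qquad(n^{-3/2}\le s\le n).
\]
Hence
\begin{equation}\label{piex}
\pi(t,\lambda)\asymp t/\lambda^2\qquad(1\le t\le n,\ t\le\lambda\le n^{3/2}).
\end{equation}
Also $M\ge n^2$, so all these values of $t$ are at most $M/4$.

Fix $t\in[1,n]$, and let $i$ be the least index with $\pi(t,\lambda_i)\le1/n$. By \eqref{piex}, $4^i\le Cnt$. Choose $t_0\in(0,t]$ with $\pi(t_0,\lambda_0)\le1/n$. Let $T_j=t_0$ for $j<i$ and $T_j=t$ for $j\ge i$. By Lemma \ref{gausslmm}(a) and (d), the $\pi_j$ decay geometrically on each of these two ranges, so $Q\le C/n$. Now \eqref{combined} gives $\me(0)\le C$ and $\me(t)\le Cn^2t$.

For the second claim, let $T_j:=4^j/(An)$, and let $I$ be the set of $j$ with $1\le T_j\le n$. Then $|I|\ge c\log n$, and $\me(T_j)\le4^jn$ for $j\in I$. Since $\lambda_j=2^{11}\sqrt{AnT_j}$, \eqref{piex} gives $\pi_j\asymp1/(An)$ for $j\in I$ and large $n$. Lemma \ref{sumlmm} completes the proof.
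\end{proof}

\begin{proof}[Proof of Theorem \ref{extthm}]
(a) The seminorm $K_{k_*}$ is $1$-Lipschitz, so $K_{k_*}(Z)$ has variance at most $1$ by the Gaussian Poincar\'e inequality. Writing $Y=\mu+\sigma Z$, we have $|K_{k_*}(Y)/\sigma-K_{k_*}(Z)|\le t\rho_*$. Now use \eqref{klower}.

(b) Let $Y'$ be an independent copy of $Y$, and let $z:=Y-Y'$. Then $\ee\|z\|^2=2n\sigma^2$ and $\ee z_i^4\le Ca^4\sigma^4$. The lower tail bound for sums of independent nonnegative variables gives
\[
\pp(\|z\|^2\le n\sigma^2)\le\exp\Bigl(-\frac{n^2\sigma^4}{2\sum_i\ee z_i^4}\Bigr)\le e^{-cn/a^4}.
\]
Apply \eqref{xitail} to $z/(\sqrt2a\sigma)$, with $x=\sqrt n/(12a)$. By the choice of $k$, this shows that $2H_k(z)\le\sigma\sqrt n/2$ except with probability $e^{-cn/a^2}$. By \eqref{interp2},
\[
\pp\bigl(K_k(Y)<\sigma\sqrt n/12\bigr)^2\le\pp\bigl(K_k(z)<\sigma\sqrt n/6\bigr)\le2e^{-cn/a^4}.
\]
Thus $n\,\pp(\hs<a\sigma)\le C(a)$. Next, $K_k(Y)\le\|\ve\|+\rho_kK(\mu)$, so
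\[
\ee\hs^2\le Ca^2\sigma^2(1+t^2\rho_k^2/n).
\]
The vector $\ve/(a\sigma)$ satisfies the hypothesis of \eqref{xitail}, so Theorem \ref{meanthm} applies with noise level $a\sigma$. Since $R(t/a)\le R(t)\le n$, the result follows.
\end{proof}

\subsection{Proof of Theorem \ref{compthm}}
Let $a^2:=\sqrt n/8$. For a unit vector $u$, let $K$ be the norm whose unit ball is the convex hull of $D$ and $\pm au$. The estimator $(u\cdot Y)u$ shows that $R(1)\le2$.

Call $x$ \emph{revealing} if $|u\cdot x|>\|x\|/a$. If $x$ is not revealing, then $K^\circ(x)=\max\{\|x\|,a|u\cdot x|\}=\|x\|$. In that case $K(x)=\|x\|$ too, because $K(x)\le\|x\|$ and $K(x)K^\circ(x)\ge\|x\|^2$.

Let $u$ be uniform on the sphere, and let $\mu=au$. Run the algorithm for at most $e^{\sqrt n}$ queries, answering each query $x$ with $\|x\|$. The queries and the output of this run depend only on $Y$ and the internal randomness. If none of them is revealing, this run agrees with the true one, and the squared error is at least $a^2-1$.

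Given $Y$, the vector $u$ has density proportional to $e^{aY\cdot u}$. Under the uniform law, $1\le\ee e^{v\cdot u}\le e^{\|v\|^2/2n}$ for all $v$. So for any unit vector $x$, with $\theta:=n/(2a)$,
\[
\pp(u\cdot x>1/a\mid Y)\le\exp\Bigl(-\frac\theta a+\frac{\theta^2+a^2\|Y\|^2}{n}\Bigr).
\]
When $\|Y\|^2\le4n$, the right side is at most $e^{-3\sqrt n/2}$. Hence the probability that some query or the output is revealing is at most
\[
2(e^{\sqrt n}+1)e^{-3\sqrt n/2}+\pp(\|Y\|^2>4n),
\]
which tends to zero. For large $n$, the risk averaged over $u$ is therefore at least $\sqrt n/10$. \qed

\subsection{Proof of Theorem \ref{regthm}}
We have $X\bh=\hm$ and $K(X\beta_0)\le|\beta_0|_1$. So the first claim is Corollary \ref{explicit}(a).

By a theorem of \cite{carl85}, for $1\le k\le p$ the set $B$ can be covered by $2^{k-1}$ Euclidean balls of radius $C\gamma\sqrt{n\log(1+p/k)/k}$. As in the proof of Corollary \ref{explicit}, $B$ contains more than $5^k$ points at mutual distances greater than $\rho/2$ whenever $\rho<\rho_k$. So $\rho_k$ is at most four times this radius. Also $\rho_0=\gamma\sqrt n$, and $\rho_k=0$ for $k\ge p$. Thus, with $t=K(X\beta_0)/\sigma$,
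\begin{equation}\label{rhoreg}
t^2\rho_k^2\le\frac{Cu^2}{k+1}\log\Bigl(e+\frac p{k+1}\Bigr)\qquad(0\le k\le n).
\end{equation}
In particular, $t^2\rho_*^2\le C(u^2/n)\log(e+p/n)$.

Let $k:=\lceil u\sqrt{\log(e+p/u)}\,\rceil$, interpreted as $0$ if $u=0$. If $k\le n$, then \eqref{rupper} and \eqref{rhoreg} give $R_X(t)\le Ck$. If $k>n$, the same bound follows from $R_X\le n$. Corollary \ref{explicit}(b) and Theorem \ref{extthm}(a) now give the two explicit bounds.

For non-Gaussian errors, use Theorem \ref{extthm}(b) in place of Corollary \ref{explicit}(b). The term $t^2\rho_k^2$ appearing there is bounded by \eqref{rhoreg}. When $64(1+R_X(t))\le n/(1600a^2)$, it is also at most $1+64R_X(t)$, by Lemma \ref{fano}. \qed

\subsection{Proof of Theorem \ref{matthm}}
The dual of the nuclear norm is the operator norm, so $w\le2\sqrt m$. Also $\rho_0=1$. Corollary \ref{explicit}(b) gives the two bounds $C(1+t^2)$ and $C(1+t\sqrt m+t^2/l)$, whose minimum is at most $C\psi(t)$.

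For the converse, recall that the minimax risk over a Euclidean ball of radius $x$ in dimension $N$, with unit noise, is at least $c\min\{x^2,N\}$. A matrix $A$ supported on the first $k$ rows satisfies $K(A)\le\sqrt k\,\|A\|$. Hence $R(t)\ge c\min\{t^2/k,km\}$ for $1\le k\le l$. Taking the best $k$ gives
\[
R(t)\ge c\min\{t^2,\ t\sqrt m,\ lm\}.
\]
Moreover, $M^2\le l\,\ee\|Z\|^2=l^2m$. By Corollary \ref{explicit}(c),
\[
1+\me_\delta(t)\ge c\bigl(1+\min\{t^2,t\sqrt m,lm\}\bigr)\Bigl(1+\frac{t^2}{l^2m}\Bigr).
\]
The right side is at least $c\psi(t)$, as one sees by considering $t\le l\sqrt m$ and $t>l\sqrt m$ separately. \qed

\end{document}
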